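\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.7cm,right=2.7cm,top=3cm,bottom=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\n}{\nabla}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\vf}{\varphi}
\newcommand{\Om}{\Omega}
\newcommand{\one}{\mathbf 1}
\newcommand{\En}{\mathcal E}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}

\title[Liouville theorems for anisotropic equations]{Liouville theorems and a priori bounds for quasilinear anisotropic elliptic equations under the Pohozaev condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
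We study positive solutions of $-\Div(B'(H(\n u))\n H(\n u))=f(u)$, where $H$ is any uniformly elliptic norm and $f$ is positive and nondecreasing. We show that subcriticality in the integral sense of Pohozaev implies a universal Harnack inequality, Liouville theorems in the whole space and in the half space, and a priori bounds for superlinear Dirichlet problems. The main tool is a rearrangement, built from optimal transport, which acts like a dilation but has no centre.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{intro}

A priori bounds for superlinear elliptic equations are usually derived from two Liouville theorems, one in the whole space and one in the half space. For equations in an anisotropic medium this scheme meets a basic difficulty. A general norm is not invariant under any reflection in a hyperplane, so moving planes are not available. In this paper we prove both Liouville theorems by another method, under the condition dictated by the Pohozaev identity.

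Let $n\geq2$. As in Castorina, Riey and Sciunzi \cite{CRS}, the starting point is the Wulff type functional
$$
I(u)=\int\left[B(H(\n u))-F(u)\right]dx .
$$
With $b=B'$ and $f=F'$, its Euler--Lagrange equation is
\begin{equation}\label{eq}
-\Div A(\n u)=f(u),\qquad A(\xi):=b(H(\xi))\n H(\xi).
\end{equation}
Our hypotheses are the following:
\begin{itemize}
\item[(i)] $H\in C^2(\R^n\setminus\{0\})$ is a norm, and $D^2H(\xi)$ is positive definite on $\n H(\xi)^\perp$ for $\xi\neq0$;
\item[(ii)] $B(t)=\int_0^tb$, where $b>0$ on $(0,\infty)$ and, for some $Q\geq1$, the function $t^{-1/Q}b(t)$ is nondecreasing and $t^{-Q}b(t)$ is nonincreasing;
\item[(iii)] $F(t)=\int_0^tf$, where $f$ is positive and nondecreasing on $(0,\infty)$;
\item[(iv)] (\emph{Pohozaev condition}) there are $p\in(1,n)$ and $p<r<p^*:=\frac{np}{n-p}$ such that
$$
t\,b(t)\geq pB(t),\qquad t\,f(t)\leq rF(t)\qquad\text{for all }t>0 .
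$$
\end{itemize}
Condition (ii) includes the Finsler $p$-Laplacian, $B(t)=t^p/p$, and sums of powers. It also includes all the functions $B$ considered in \cite{CRS}. These are of class $C^2$ on $(0,\infty)$ and satisfy, for some $q>1$, $k\in[0,1]$ and $\Gamma\geq1$,
\begin{equation}\label{crs}
\Gamma^{-1}(k+t)^{q-2}\leq \frac{B'(t)}{t},\ B''(t)\leq\Gamma(k+t)^{q-2}.
\end{equation}
Solutions are always $C^1$ functions satisfying \eqref{eq} weakly. We allow $f$ to have jumps, since these appear in blow-up limits. In that case $f(u)$ stands for a measurable function lying between $f(u-)$ and $f(u+)$.

Under (i)--(iv) we obtain three results.
\begin{itemize}
\item Every positive solution in a Wulff ball of radius $2R$ satisfies, on the concentric ball of radius $R$,
$$
\sup u\leq C\inf u,\qquad F(u)\leq C\,B(u/R),
$$
with $C=C(n,H,Q,p,r)$. In particular there is no positive solution in $\R^n$ (Theorem \ref{harnack}).
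\item There is no bounded positive solution in a half space with zero boundary values (Theorem \ref{half}).
\item If \eqref{crs} holds and $F/B\to\infty$ at infinity, the positive solutions of the Dirichlet problem in a smooth bounded domain are uniformly bounded. Here (iii) and (iv) are needed only for large $t$ (Theorem \ref{global}).
\end{itemize}
The bound on $r$ is sharp: for $B(t)=t^p/p$ and $f(t)=t^{p^*-1}$ there are positive entire solutions, see \cite{CFR}.

For the Laplacian, the Liouville theorem and the blow-up method go back to Gidas and Spruck \cite{GS1,GS2}. The $p$-Laplacian was treated by Serrin and Zou \cite{SZ} and Zou \cite{Zo}, and universal local estimates were studied in \cite{SZ,PQS}. Liouville theorems for the Finsler $p$-Laplacian were proved in \cite{LWY} in the whole space, and in \cite{CDGL} in convex cones with Neumann conditions. In the whole space these works rely on differential identities which involve $f'$. The typical assumption is that $t^{1-r}f(t)$ is nonincreasing.

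The condition on $f$ in (iv) says only that $t^{-r}F(t)$ is nonincreasing. It gives no upper bound for $tf'/f$, which may be arbitrarily large on infinitely many intervals. De Figueiredo, Lions and Nussbaum \cite{DLN} obtained a priori bounds under a condition of this kind for the Laplacian in convex domains, using moving planes near the boundary. In the whole space, the difficulty with the Pohozaev identity lies in its boundary terms on large spheres. Estimating them directly leads to further restrictions on the growth or on the dimension \cite{So,QS}. For pure powers, the Lane--Emden system studied in \cite{So} has recently been settled in all dimensions \cite{OAI}. None of these works covers (iv) for a general norm.

Our proof avoids the boundary terms. The Pohozaev identity comes from comparing $w$ with $w(\cdot/\lambda)$, and this moves distant points a long way. In Section \ref{dil} we associate with each compactly supported $w\geq0$ a function $v\geq w$ which has the same distribution as $w(\cdot/\lambda)$ and no more energy. Roughly speaking, each piece of each superlevel set expands where it is, by an amount proportional to its own thickness. We call $v$ the \emph{local dilation} of $w$.

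The construction draws on several known ideas. The operation on sets is a Monge analogue of partial balayage \cite{GuS} and of the Wasserstein projection onto bounded densities \cite{DMSV}, and it is related to sandpile models \cite{AEW}. We analyse it by needle decomposition \cite{Kl,CM1,Oh}. The passage from neighbourhoods of sets to energies follows the theory of smoothing rearrangements \cite{BS,BGGK}. Testing an equation with a rearrangement close to the identity is in the spirit of Brock \cite{Br}.

After some preliminaries (Section \ref{notation}) and the construction (Section \ref{dil}), we prove the local estimates in Section \ref{local}. A Hopf type bound then gives the Liouville theorem in the half space (Section \ref{halfsec}), and the global estimates follow (Section \ref{globalsec}).

\section{Notation and some analytic and geometrical tools}\label{notation}

We write $\|x\|=\sup\{\la x,\xi\ra:H(\xi)\leq1\}$ for the dual norm. The open Wulff balls are $W_\rho(y)=\{x:\|x-y\|<\rho\}$, and $W_\rho=W_\rho(0)$. Distances, lengths and Lipschitz constants refer to $\|\cdot\|$. For $x\neq0$ one has $H(\n\|x\|)=1$ and $\n H(\n\|x\|)=x/\|x\|$.

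By (ii), $B$ is convex, $B(t)\leq tb(t)\leq(Q+1)B(t)$, and $B(\kappa t)\leq\kappa^{Q+1}B(t)$ for $\kappa\geq1$. Moreover, for every $\tau>0$,
\begin{equation}\label{young}
|\la A(\xi),\zeta\ra|\leq b(H(\xi))H(\zeta),\qquad b(s)t\leq\tau B(t)+C_\tau B(s).
\end{equation}
By (iv), $t^{-p}B(t)$ is nondecreasing and $t^{-r}F(t)$ is nonincreasing. The inequality $r<p^*$ is equivalent to
\begin{equation}\label{N}
N:=\frac{pr}{r-p}>n .
\end{equation}
If $u$ solves \eqref{eq}, then $u(x_0+\rho\,\cdot)/M$ solves the same equation with $B$ and $F$ replaced by
\begin{equation}\label{scale}
\frac{B(Mt/\rho)}{B(M/\rho)}\qquad\text{and}\qquad\frac{F(Mt)}{B(M/\rho)} .
\end{equation}
This pair satisfies (ii)--(iv) with the same $Q,p,r$.

A \emph{supersolution} is a function with $-\Div A(\n u)\geq0$, and a \emph{subsolution} satisfies the opposite inequality. The weak comparison principle holds because $A$ is strictly monotone. By (i) and (ii), the eigenvalues of $DA(\xi)$ are comparable to $b(|\xi|)/|\xi|$. We may therefore use the following results of Lieberman \cite{Li2}, whose constants depend only on $n,H,Q$.
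\begin{itemize}
\item[(a)] There is $\sigma>0$ such that every nonnegative supersolution in $W_{4R/3}$ satisfies
$$
\Big(R^{-n}\int_{W_R}u^\sigma\Big)^{1/\sigma}\leq C\inf_{W_R}u .
$$
In particular it is either positive or identically zero.
\item[(b)] Every subsolution $z$ in $W_\rho(x)$ satisfies $z(x)\leq C\rho^{-n}\int_{W_\rho(x)}z_+$.
\item[(c)] If $B(1)=1$ and $|u|+|\Div A(\n u)|\leq K$ in $W_1$, then $u$ is bounded in $C^{1,\alpha}(W_{1/2})$, with constants depending also on $K$.
\end{itemize}
In \cite{Li2} the function $b$ is $C^1$. Since the constants do not depend on this, our case follows by mollifying $b$ in the variable $\log t$.

We also need a barrier. For $c>0$ let $\Psi=c\rho^{-nQ}$, where $\rho=\|x-y\|$. Then $\Div A(\n\Psi)=-\rho^{1-n}\big(\rho^{n-1}b(|\Psi'|)\big)'$, and $\rho^{n-1}b(|\Psi'|)$ is nonincreasing by (ii). Hence
\begin{equation}\label{barrier}
c\,\|x-y\|^{-nQ}\ \text{ is a subsolution in }\R^n\setminus\{y\}.
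\end{equation}

\begin{lemma}\label{thick}
For every $\gamma\in(0,1)$ there is $\theta>0$ with the following property. If $u\geq0$ is a supersolution in $\R^n$, $s>0$ and $|W_\rho(y)\cap\{u\leq s\}|\leq\theta|W_\rho|$, then $u>\gamma s$ in $W_\rho(y)$.
\end{lemma}
\begin{proof}
Let $\tau\in(0,1)$. Applying (b) to $s-u$ on balls of radius $\tau\rho$, we get $u\geq(1-C\theta\tau^{-n})s$ in $W_{(1-\tau)\rho}(y)$. Outside this ball we compare $u$ with \eqref{barrier}, which vanishes at infinity. This gives $u\geq(1-C\theta\tau^{-n})(1-\tau)^{nQ}s$ in $W_\rho(y)$. Choose first $\tau$ and then $\theta$ small.
\end{proof}

\begin{lemma}\label{inf}
If $u$ is a positive solution of \eqref{eq} in $W_{2R}$ and $m=\inf_{W_R}u$, then $F(m)\leq CB(m/R)$.
\end{lemma}
\begin{proof}
In $W_R$ we have $f(u)\geq\kappa:=F(m)/m$. The function $\Psi(x)=\int_{\|x\|}^Rb^{-1}(\kappa\rho/n)\,d\rho$ solves $-\Div A(\n\Psi)=\kappa$ and vanishes on $\partial W_R$. Hence $u\geq\frac R2b^{-1}\big(\frac{\kappa R}{2n}\big)$ in $W_{R/2}$. By (a), $b^{-1}\big(\frac{\kappa R}{2n}\big)\leq Cm/R$. Thus $\kappa R\leq Cb(m/R)$, and we multiply by $m/R$.
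\end{proof}

Finally we recall the needle decomposition. Let $\phi$ be a compactly supported $1$-Lipschitz function. A \emph{ray} of $\phi$ is a maximal open segment along which $\phi$ decreases at unit rate. Distinct rays are disjoint. We identify a ray with an interval $(0,L)$ by arclength, in the direction in which $\phi$ decreases.

\begin{theorem}[\cite{Kl,CM1,CM2,Oh}]\label{needle}
Let $g\in L^1(\R^n)$ satisfy $\int g=0$ and $\int\|x\||g|<\infty$. Suppose that $\phi$ maximizes $\int g\psi$ among all $1$-Lipschitz functions $\psi$, and let $\mathcal T$ be the union of its rays. Then $g=0$ a.e.\ outside $\mathcal T$, and Lebesgue measure on $\mathcal T$ is an integral of finite measures $\mu$, each carried by one ray. On almost every ray, $\mu=h(\rho)\,d\rho$ with $h^{1/(n-1)}$ positive and concave, and
$$
\int_{(\rho,L)}g\,d\mu\leq0\qquad\text{for all }\rho\in[0,L).
$$
\end{theorem}

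The cited theory applies because a strictly convex normed space with Lebesgue measure is a non-branching $CD(0,n)$ space. The two assertions about $g$ express that an optimal plan from $g_+$ to $g_-$ moves mass only along rays, in the direction of decreasing $\phi$. The Brunn--Minkowski inequality for the convex set $\{(\rho,z)\in(0,L)\times\R^{n-1}:|z|^{n-1}<h(\rho)\}$ shows that
\begin{equation}\label{bm}
\rho\mapsto\mu((a,\rho))^{1/n}\ \text{ is concave on }[a,L],\qquad\text{for every }a\in[0,L).
\end{equation}

\section{Local dilation}\label{dil}

Throughout this section $\lambda>1$ is fixed and $\e=\lambda^n-1$. We first dilate sets. Let $\mathcal K$ be the class of compactly supported $1$-Lipschitz functions, and let $\mathcal K_+$ consist of the nonnegative ones. For a bounded open set $E$ we consider the linear functional
$$
J_E(\phi)=\int_{\R^n}(\lambda^n\one_E-1)\,\phi\,dx .
$$

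\begin{lemma}\label{exist}
$J_E$ has a least maximizer $\phi_E$ in $\mathcal K_+$. For $\chi\in\mathcal K_+$,
\begin{equation}\label{crit}
J_E\big((\phi_E-\chi)_+\big)\leq0\quad\Longrightarrow\quad\phi_E\leq\chi .
\end{equation}
Moreover $E\subset E'$ implies $\phi_E\leq\phi_{E'}$.
\end{lemma}
\begin{proof}
If $J_E(\phi)\geq0$ and $M=\max\phi$, then $cM^{n+1}\leq\int\phi\leq\lambda^n|E|M$. So $M\leq M_0$, with $M_0$ independent of $\phi$. Replacing $\phi$ by $\min\{\phi,(M_0-\dist(\cdot,E))_+\}$ does not decrease $J_E$ and does not increase $\int\phi$. By the Arzel\`a--Ascoli theorem there is a maximizer $\phi_E$ whose integral is least among all maximizers. Since
$$
J_E(\max\{\phi,\psi\})+J_E(\min\{\phi,\psi\})=J_E(\phi)+J_E(\psi),
$$
the minimum of two maximizers is a maximizer. Hence $\phi_E$ lies below every maximizer.

Under the assumption in \eqref{crit}, $\min\{\phi_E,\chi\}=\phi_E-(\phi_E-\chi)_+$ is a maximizer, so $\phi_E\leq\chi$. If $E\subset E'$ and $\zeta=(\phi_E-\phi_{E'})_+$, then
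$$
J_E(\zeta)\leq J_{E'}(\zeta)=J_{E'}(\max\{\phi_E,\phi_{E'}\})-J_{E'}(\phi_{E'})\leq0,
$$
and \eqref{crit} applies.
\end{proof}

The \emph{local dilation} of $E$ is the bounded open set
$$
E^\sharp=\{\phi_E>0\}.
$$
It increases with $E$. We now compute its measure.

\begin{lemma}\label{volume}
We have $|E\setminus E^\sharp|=0$ and $|E^\sharp|=\lambda^n|E|$. The rays of $\phi_E$ lie in $E^\sharp$ and cover it up to a null set. Theorem \ref{needle} applies to $\phi_E$, and on almost every ray
\begin{equation}\label{tail}
\lambda^n\mu\big(E\cap(\rho,L)\big)\leq\mu\big((\rho,L)\big)\qquad\text{for all }\rho\in[0,L).
\end{equation}
\end{lemma}
\begin{proof}
Write $\phi=\phi_E$. The set of measurable functions $\beta:\R^n\to[0,1]$ is convex and weak$^*$ compact. For $\psi\in\mathcal K$,
$$
\min_\beta\int(\lambda^n\one_E-\beta)\psi=\lambda^n\int_E\psi-\int\psi_+\leq J_E(\psi_+)\leq J_E(\phi).
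$$
By the minimax theorem there is a single $\beta$ such that $g=\lambda^n\one_E-\beta$ satisfies
\begin{equation}\label{dual}
\int g\psi\leq J_E(\phi)\qquad\text{for all }\psi\in\mathcal K .
\end{equation}
The choice $\psi=\phi$ gives $\beta=1$ a.e.\ on $E^\sharp$, and so $\int g\phi=J_E(\phi)$.

Let $\omega_j=(j-\|x\|)_+$. Taking $\psi=\pm\omega_j$, dividing by $j$ and letting $j\to\infty$, we find $\int\beta=\lambda^n|E|$. Taking $\psi=-\min\{\|x\|,\omega_j\}$, we find $\int\|x\|\beta<\infty$. By truncation between $-\omega_j$ and $\omega_j$, \eqref{dual} extends to all $1$-Lipschitz $\psi$. Thus Theorem \ref{needle} applies to $g$ and $\phi$.

Since $\phi\geq0$ and rays are open, every ray lies in $E^\sharp$. Hence $\lambda^n\one_E=\beta\leq1$ a.e.\ outside $E^\sharp$. As $\lambda>1$, this forces $|E\setminus E^\sharp|=0$ and $\beta=\one_{E^\sharp}$, so $|E^\sharp|=\lambda^n|E|$. On $E^\sharp$ we have $g=\lambda^n\one_E-1\neq0$. The remaining assertions now follow from Theorem \ref{needle}.
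\end{proof}

The next lemma is the key point. It says that the operation enlarges the gap between nested sets at least by the factor $\lambda$, as a true dilation does.

\begin{lemma}\label{gap}
If $E,E'$ are bounded open sets, $t>0$ and $E+W_t\subset E'$, then $E^\sharp+\overline{W}_{\lambda t}\subset(E')^\sharp$.
\end{lemma}
\begin{proof}
Let $\chi=(\phi_{E'}-\lambda t)_+$ and $\zeta=(\phi_E-\chi)_+$. It suffices to prove $J_E(\zeta)\leq0$. Indeed \eqref{crit} then gives $\phi_{E'}>\lambda t$ on $E^\sharp$, and $\phi_{E'}$ is $1$-Lipschitz.

The rays of $\phi_{E'}$ cover almost all of $E$, and $\zeta\geq0$. It is therefore enough to show that
\begin{equation}\label{goal}
\int(\lambda^n\one_E-1)\zeta\,d\mu\leq0
\end{equation}
on each ray $(0,L)$ of $\phi_{E'}$ on which \eqref{bm} holds and \eqref{tail} holds for $E'$. We may assume that the ray meets $E$. Let $a$ be the supremum of $E$ on the ray, and let $L'=L-\lambda t$.

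The set $E'$ contains $(a-t,a+t)\cap(0,L)$. By \eqref{tail} it contains no interval $(\rho,L)$, so $a+t<L$. By \eqref{tail} and \eqref{bm},
$$
\lambda^n\mu((a,a+t))\leq\mu((a,L))\leq\Big(\frac{L-a}{t}\Big)^n\mu((a,a+t)).
$$
Hence $a\leq L'$. We claim that
\begin{equation}\label{claim}
\lambda^n\mu\big(E\cap(\rho,L')\big)\leq\mu\big((\rho,L')\big)\qquad\text{for }0\leq\rho<L' .
\end{equation}
This is trivial for $\rho\geq a$. Let $\rho<a$ and put $V(s)=\mu((0,s))$.

If $\lambda^nV(a)\leq V(L')$, the left side of \eqref{claim} is at most $\lambda^n(V(a)-V(\rho))\leq V(L')-V(\rho)$, as required.

Suppose instead that $\lambda V(a)^{1/n}>V(L')^{1/n}$. Since $a\leq L'$ and $a+t\leq L$, the mean slope of the concave function $V^{1/n}$ on $[a,a+t]$ is at least its mean slope on $[L',L]$. That is,
$$
\lambda V(a+t)^{1/n}-\lambda V(a)^{1/n}\geq V(L)^{1/n}-V(L')^{1/n}.
$$
As $s\mapsto s^n$ is convex and increasing, it follows that $\lambda^n\mu((a,a+t))\geq\mu((L',L))$. On the other hand, \eqref{tail} for $E'$ gives
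$$
\lambda^n\mu\big(E\cap(\rho,L')\big)+\lambda^n\mu((a,a+t))\leq\mu((\rho,L)).
$$
Subtracting, we obtain \eqref{claim}.

On the ray we have $\phi_{E'}(\rho)\geq L-\rho$. So $\chi$ has slope $-1$ on $(0,L')$, and $\zeta$ is nondecreasing there. Applying \eqref{claim} to its superlevel sets, we get $\lambda^n\int_E\zeta\,d\mu\leq\int_{(0,L')}\zeta\,d\mu$. This implies \eqref{goal}.
\end{proof}

Next we locate the new volume. For $y\in E$ let $W^y=W_{\phi_E(y)}(y)$, which is contained in $E^\sharp$. We say that $y$ is \emph{good} if $\phi_E(y)>0$ and $|W^y\setminus E|\leq\sqrt\e\,|W^y|$.

\begin{lemma}\label{where}
The points of $E$ which are not good have measure at most $3^n\sqrt\e\,|E|$. If $G\subset E$ is measurable and $U=\bigcup_{y\in G}W^y$, then $|U\setminus E|\geq\e|G|$.
\end{lemma}
\begin{proof}
At almost every point of $E$ which is not good, the maximal function of $\one_{E^\sharp\setminus E}$ over Wulff balls exceeds $\sqrt\e$. Since $|E^\sharp\setminus E|=\e|E|$, the first assertion is the weak type maximal inequality.

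Consider a ray of $\phi_E$ which meets $G$, and let $\rho$ be the infimum of $G$ on it. If $y\in G$ lies on the ray, then $W^y$ contains the part of the ray beyond $y$. Hence $(\rho,L)\subset U$. By \eqref{tail},
$$
\mu(U\setminus E)\geq\mu\big((\rho,L)\setminus E\big)\geq\e\,\mu\big(E\cap(\rho,L)\big)\geq\e\,\mu(G).
$$
Integrating over the rays gives the second assertion.
\end{proof}

We can now pass from sets to functions.

\begin{theorem}[Local dilation]\label{dilation}
Let $w\geq0$ be Lipschitz with compact support, and let $E_s=\{w>s\}$. There is a Lipschitz function $v\geq w$ with compact support such that $\{v>s\}=E_s^\sharp$ up to a null set, for every $s>0$. In particular $|\{v>s\}|=\lambda^n|E_s|$. Moreover
\begin{equation}\label{ps}
\int B(H(\n v))\,dx\leq\lambda^n\int B\Big(\frac{H(\n w)}{\lambda}\Big)dx .
\end{equation}
\end{theorem}
\begin{proof}
Let $v(x)=\sup\{s>0:x\in E_s^\sharp\}$, with $\sup\emptyset=0$. This function is bounded and vanishes outside $\{w>0\}^\sharp$. The set $\{v>s\}=\bigcup_{s'>s}E_{s'}^\sharp$ is contained in $E_s^\sharp$, and by Lemma \ref{volume} it has the same measure. The same lemma gives $v\geq w$ a.e.

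For a function $z$ put $z_t(x)=\sup\{z(y):\|y-x\|\leq t\}$. Lemma \ref{gap} gives
\begin{equation}\label{incl}
\{v_{\lambda t}>s\}\subset E_s^\sharp+\overline W_{\lambda t}\subset\{w_t>s\}^\sharp .
\end{equation}
If $w$ is $K$-Lipschitz, then $\{w_t>s+Kt\}\subset E_s$. So \eqref{incl} implies $v_{\lambda t}\leq v+Kt$, and $v$ is Lipschitz.

For bounded open sets $P$ and $E$, monotonicity and Lemma \ref{volume} yield
$$
|P^\sharp\setminus E^\sharp|\leq|(P\cup E)^\sharp|-|E^\sharp|=\lambda^n|P\setminus E| .
$$
Together with \eqref{incl}, this gives, for every $\tau\geq0$,
\begin{align*}
\int(v_{\lambda t}-v-\tau)_+&=\int_0^\infty\big|\{v_{\lambda t}>s+\tau\}\setminus\{v>s\}\big|\,ds\\
&\leq\lambda^n\int_0^\infty\big|\{w_t>s+\tau\}\setminus E_s\big|\,ds=\lambda^n\int(w_t-w-\tau)_+ .
\end{align*}
Since $B(s)=\int_0^\infty(s-\tau)_+\,db(\tau)$, we deduce
$$
\int B\Big(\frac{v_{\lambda t}-v}{\lambda t}\Big)\leq\lambda^n\int B\Big(\frac{w_t-w}{\lambda t}\Big).
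$$
At points of differentiability, $(z_t-z)/t\to H(\n z)$ as $t\to0$. Dominated convergence gives \eqref{ps}.
\end{proof}

\section{Local a priori estimates}\label{local}

We begin with bounded entire solutions. We cut off such a solution at a well chosen radius and test the equation with the local dilation of the result.

\begin{proposition}\label{entire}
Under {\rm(i)--(iv)}, equation \eqref{eq} has no bounded positive solution in $\R^n$.
\end{proposition}
\begin{proof}
Suppose that $u$ is one. By \eqref{scale} we may assume $u\leq1$. In this proof constants may depend on $B$, $F$ and $u$. Since $r<p^*$, we can fix $\gamma\in(0,1)$ and then $\e\in(0,1)$ so that
\begin{equation}\label{choice}
(1-3^n\sqrt\e)\,\gamma^{r-1}>\frac r{p^*},\qquad\sqrt\e\leq\theta,
\end{equation}
where $\theta$ is given by Lemma \ref{thick}. Let $\lambda^n=1+\e$.

\smallskip
\emph{Step 1: choice of the radius.} Let
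$$
e=B(H(\n u))+F(u),\qquad\En(R)=\int_{W_R}e .
$$
By (c), $\n u$ is bounded, so $0<\En(R)\leq CR^n$. Fix $\delta\in(0,1/2)$. There are arbitrarily large $R$ such that
$$
\En((1+\delta)R)\leq\Big(\frac{1+\delta}{1-\delta}\Big)^{n+1}\En((1-\delta)R),
$$
since otherwise $\En(R)\geq cR^{n+1}$ for large $R$. For such an $R$ put $D=\En(R)\geq\En(1)$ and $S=W_{(1+\delta)R}\setminus W_{(1-\delta)R}$. Then
\begin{equation}\label{s1}
\int_Se\leq C\delta D .
\end{equation}
For $t\leq1$ we have $B(t)\leq B(1)t^p$ and $F(t)\geq F(1)t^r$. By H\"older's inequality,
\begin{equation}\label{s2}
\int_{W_{(1+\delta)R}}B\Big(\frac u{\delta R}\Big)\leq C\delta^{-p}R^{\,n-p-np/r}D^{p/r}\leq\delta D
\end{equation}
if $R$ is large, because $n-p-np/r<0$.

Let $m=\inf_{W_{2R}}u$. Lemma \ref{inf} gives $F(1)m^r\leq F(m)\leq C(m/R)^p$. Hence $m\leq CR^{-p/(r-p)}$ and $F(m)\leq CR^{-N}$. By (a) and Chebyshev's inequality, there is $C_\delta\geq1$, independent of $R$, such that $s_*:=C_\delta m$ satisfies
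\begin{equation}\label{s3}
2\,|\{u>s_*\}\cap W_{2R}|\leq|W_{\delta R}| .
\end{equation}
By \eqref{N}, for $R$ large we also have
\begin{equation}\label{s4}
F(s_*)\,|W_{2R}|\leq C\,C_\delta^{\,r}R^{n-N}\leq\delta D .
\end{equation}
For each $\delta$ we fix a radius $R$ satisfying \eqref{s1}--\eqref{s4}. Below, $o(D)$ and $O(D)$ refer to the limit $\delta\to0$, with $\gamma$ and $\e$ fixed.

\smallskip
\emph{Step 2: testing the equation.} Let $0\leq\eta\leq1$ be equal to $1$ on $W_R$ and to $0$ outside $W_{(1+\delta)R}$, with $H(\n\eta)\leq1/(\delta R)$. Let $w=\eta u$, and let $v$ be given by Theorem \ref{dilation}. We claim that
\begin{equation}\label{test}
\int\la A(\n w),\n\vf\ra=\int\eta f(u)\vf+o(D)\qquad\text{for }\vf=w\text{ and for }\vf=v .
\end{equation}
Use $\eta\vf$ as a test function in \eqref{eq}. The error in \eqref{test} is then bounded by a sum of terms $\int_Sb(X)Y$, with
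$$
X\in\{H(\n u),H(\n w)\},\qquad Y\in\{H(\n\vf),\vf/(\delta R)\}.
$$
By \eqref{s1} and \eqref{s2}, $\int_SB(X)=o(D)$. By the same bounds and Theorem \ref{dilation}, $\int B(Y)=O(D)$. So \eqref{test} follows from \eqref{young}.

Taking $\vf=w$ and using (iv) and \eqref{s1}, we get
\begin{equation}\label{nehari}
p\int B(H(\n w))\leq r\int F(w)+o(D).
\end{equation}
Since $w=u$ on $W_R$, it follows that
\begin{equation}\label{big}
D\leq\Big(1+\frac rp\Big)\int F(w)+o(D).
\end{equation}

\smallskip
\emph{Step 3: upper bound.} By the convexity of $B\circ H$, \eqref{ps} and (iv),
$$
\int\la A(\n w),\n v-\n w\ra\leq\int B(H(\n v))-\int B(H(\n w))\leq(\lambda^{n-p}-1)\int B(H(\n w)).
$$
Now $\lambda^{n-p}-1\leq\frac{n-p}n\e$. So \eqref{test} and \eqref{nehari} give
\begin{equation}\label{upper}
\int\eta f(u)(v-w)\leq\e\,\frac r{p^*}\int F(w)+o(D).
\end{equation}

\smallskip
\emph{Step 4: lower bound.} Let $E_s=\{w>s\}$ with $s>s_*$. By \eqref{s3}, $|E_s^\sharp|\leq|W_{\delta R}|$. Hence every ball $W^y$ associated with $E_s$ has radius at most $\delta R$. Let $G_s$ be the set of good points of $E_s$ which lie in $W_{(1-\delta)R}$, and let $U_s=\bigcup_{y\in G_s}W^y$.

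Then $U_s\subset E_s^\sharp\cap W_R$, so $\eta=1$ on $U_s$. Since $u>s$ on $E_s$ and $\sqrt\e\leq\theta$, Lemma \ref{thick} gives $u>\gamma s$ on $U_s$. By Lemma \ref{where},
$$
\int_{E_s^\sharp\setminus E_s}\eta f(u)\geq f(\gamma s)\,\e|G_s|\geq\e f(\gamma s)\Big[(1-3^n\sqrt\e)|E_s|-|E_s\cap S|\Big].
$$
We integrate over $s>s_*$. By \eqref{s4} and \eqref{s1},
$$
\int_0^{s_*}f(\gamma s)|E_s|\,ds+\int_0^\infty f(\gamma s)|E_s\cap S|\,ds\leq F(s_*)|W_{2R}|+\int_SF(u)=o(D).
$$
Moreover
$$
\int_0^\infty f(\gamma s)|E_s|\,ds=\gamma^{-1}\int F(\gamma w)\geq\gamma^{r-1}\int F(w).
$$
Therefore
\begin{equation}\label{lower}
\int\eta f(u)(v-w)=\int_0^\infty\!\!\int_{E_s^\sharp\setminus E_s}\eta f(u)\,dx\,ds\geq\e(1-3^n\sqrt\e)\gamma^{r-1}\int F(w)-o(D).
\end{equation}
By \eqref{choice}, \eqref{upper} and \eqref{lower}, $\int F(w)=o(D)$. This contradicts \eqref{big}.
\end{proof}

To turn this into an estimate we use the compactness of our class of equations.

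\begin{remark}\label{compact}\rm
Let $(B_j,F_j)$ satisfy (ii)--(iv) with fixed $Q,p,r$, and let $B_j(1)=F_j(1)=1$. Then $f_j(t)\leq r\max\{1,t\}^{r-1}$, and $F_j(t)\geq t^r$ on $[0,1]$. Along a subsequence, $b_j$ and $F_j$ converge locally uniformly on $[0,\infty)$, and the limit pair $(B,F)$ satisfies (ii)--(iv).

Suppose that corresponding positive solutions $u_j$ converge in $C^1_{loc}$ of a domain to $u\not\equiv0$. Then $u$ is a supersolution, so it is positive by (a). Passing to the limit in $F_j(t)\geq F_j(u_j)+f_j(u_j)(t-u_j)$, we see that the weak$^*$ limit of $f_j(u_j)$ lies between $f(u-)$ and $f(u+)$. Thus $u$ solves the limit equation.
\end{remark}

\begin{theorem}[Universal Harnack inequality and Liouville theorem]\label{harnack}
Assume {\rm(i)--(iv)}. There is $C=C(n,H,Q,p,r)$ such that every positive solution of \eqref{eq} in $W_{2R}$ satisfies
$$
\sup_{W_R}u\leq C\inf_{W_R}u,\qquad F(u)\leq C\,B(u/R)\quad\text{in }W_R .
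$$
Moreover, \eqref{eq} has no positive solution in $\R^n$.
\end{theorem}
\begin{proof}
Suppose that the first inequality fails. By \eqref{scale}, there are pairs $(B_j,F_j)$ satisfying (ii)--(iv) and positive solutions $u_j$ in $W_2$ with $\inf_{W_1}u_j=1$ and $\sup_{W_1}u_j\to\infty$. By (a), $\int_{W_{3/2}}u_j^\sigma\leq C$.

Let $x_j$ maximize $(\frac32-\|x\|)^{n/\sigma}u_j(x)$ on $\overline W_{3/2}$. Put $M_j=u_j(x_j)$ and $\rho_j=\frac12(\frac32-\|x_j\|)$. Then $M_j^\sigma\rho_j^n\to\infty$. The functions $U_j=u_j(x_j+\rho_j\,\cdot)/M_j$ satisfy
\begin{equation}\label{spike}
U_j(0)=1,\qquad U_j\leq2^{n/\sigma}\ \text{ in }W_1,\qquad\int_{W_1}U_j^\sigma\to0 .
\end{equation}
Define $\ell_j$ by $B_j(M_j/\ell_j)=F_j(M_j)$. Suppose that $\rho_j/\ell_j$ is bounded along a subsequence. By \eqref{scale} the right sides of the equations for $U_j$ are then bounded. By (c) the $U_j$ are equicontinuous in $W_{1/2}$, which contradicts \eqref{spike}.

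Hence $\rho_j/\ell_j\to\infty$. The functions $u_j(x_j+\ell_j\,\cdot)/M_j$ are uniformly bounded on $W_{\rho_j/\ell_j}$ and equal $1$ at the origin. Their equations are normalized as in Remark \ref{compact}. By (c), a subsequence converges to a bounded positive entire solution of an equation satisfying (i)--(iv). This contradicts Proposition \ref{entire}.

The second inequality follows from the first and Lemma \ref{inf}. Finally, a positive entire solution satisfies $u\leq Cu(0)$ everywhere, so it is excluded by Proposition \ref{entire}.
\end{proof}

\section{Liouville theorem in the half space}\label{halfsec}

Let $\R^n_+=\{x_n>0\}$. Any half space can be brought to this position by a rotation, which replaces $H$ by another norm satisfying (i). We combine a quantitative Hopf bound with a Rellich identity of the kind used in \cite{EL}. No monotonicity of the solution is needed.

\begin{theorem}\label{half}
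Under {\rm(i)--(iv)}, equation \eqref{eq} has no bounded solution $u\in C^1(\overline{\R^n_+})$ with $u>0$ in $\R^n_+$ and $u=0$ on $\partial\R^n_+$.
\end{theorem}
\begin{proof}
Suppose that $u$ is one. We may assume $u\leq1$. Put
$$
e=B(H(\n u))+F(u),\qquad\En(R)=\int_{\{|x'|<R,\ 0<x_n<R\}}e .
$$
The Caccioppoli inequality, obtained by testing \eqref{eq} with $\omega^{Q+1}u$ for a cut-off $\omega$, gives $\En(R)\leq CR^n$ for $R\geq1$.

\smallskip
\emph{Step 1: pointwise bounds.} Let $x=(x',t)$. We apply Theorem \ref{harnack} on a ball of radius $ct$ about $x$, and then (c) after the scaling \eqref{scale}. This gives $F(u(x))\leq CB(u(x)/t)$ and $|\n u(x)|\leq Cu(x)/t$. Hence
\begin{equation}\label{h1}
e(x)\leq C\,B(u(x)/t).
\end{equation}
For $t\geq1$ we get $u^r\leq C(u/t)^p$, and therefore
\begin{equation}\label{h2}
e(x',t)\leq Ct^{-N}\qquad(t\geq1).
\end{equation}

Let $W_t(y)\subset\R^n_+$ be the ball tangent to the boundary at $(x',0)$. A Harnack chain of bounded length gives $u\geq cu(x)$ on $W_{t/2}(y)$. Comparison with \eqref{barrier} gives
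$$
u(z)\geq c'u(x)\Big[\Big(\frac t{\|z-y\|}\Big)^{nQ}-1\Big]\qquad\text{for }z\in W_t(y)\setminus W_{t/2}(y).
$$
Thus $H(\n u(x',0))\geq c\,u(x)/t$. With \eqref{h1}, this yields
\begin{equation}\label{h3}
e(x',t)\leq C\,B\big(H(\n u(x',0))\big)\qquad(t>0).
\end{equation}

\smallskip
\emph{Step 2: the Rellich identity.} Among its compactly supported perturbations, $u$ minimizes the convex functional $z\mapsto\int[B(H(\n z))-f(u)z]$. Take $z=u(x+\tau\omega(x)\mathbf e_n)$ with $\omega\in C^1_c(\R^n_+)$, change variables in the first term, and differentiate at $\tau=0$. Since $f(u)\n u=\n F(u)$ a.e., we obtain
$$
\int\Big[u_{x_n}\la A(\n u),\n\omega\ra-\big(B(H(\n u))-F(u)\big)\omega_{x_n}\Big]=0 .
$$
Now let $\omega\in C^1_c(\R^n)$. Apply this identity to $\omega\,\vartheta(x_n/\tau)$, where $\vartheta$ is smooth, vanishes near $0$ and equals $1$ on $[1,\infty)$. On the boundary $\n u$ is normal and $F(u)=0$. Letting $\tau\to0$, we get
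$$
\int_{\{x_n=0\}}\omega\,\Big[H(\n u)\,b(H(\n u))-B(H(\n u))\Big]\leq C\int_{\R^n_+}|\n\omega|\,e .
$$
By (iv) the bracket is at least $(p-1)B(H(\n u))$. A standard cut-off therefore gives
\begin{equation}\label{h4}
\int_{\{|x'|<R\}}B\big(H(\n u(x',0))\big)\,dx'\leq\frac CR\,\En(2R).
\end{equation}

\smallskip
\emph{Step 3: iteration.} Let $\tau\in(0,1)$ and $R\geq1/\tau$. We use \eqref{h3} and \eqref{h4} where $x_n<\tau R$, and \eqref{h2} where $x_n\geq\tau R$. This gives
$$
\En(R)\leq C\tau\,\En(2R)+C_\tau R^{n-N},
$$
with $C$ independent of $\tau$. Fix $\tau$ with $C\tau\leq2^{-n-1}$. Iterating $j$ times,
$$
\En(R)\leq2^{-j(n+1)}\En(2^jR)+2C_\tau R^{n-N}.
$$
The first term tends to $0$ as $j\to\infty$. By \eqref{N}, it follows that $\En(R)\to0$ as $R\to\infty$. This is impossible, since $\En$ is positive and nondecreasing.
\end{proof}

\section{Global a priori estimates}\label{globalsec}

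With both Liouville theorems available, the blow-up method of \cite{GS2} applies.

\begin{theorem}\label{global}
Let $\Om\subset\R^n$ be a smooth bounded domain. Let $H$ satisfy {\rm(i)}, let $B$ satisfy \eqref{crs} with $B(0)=0$, and let $f:[0,\infty)\to\R$ be continuous. Assume that for some $T>0$ the function $f$ is positive and nondecreasing on $[T,\infty)$, that {\rm(iv)} holds for $t\geq T$, and that $F(t)/B(t)\to\infty$ as $t\to\infty$. Then there are $\alpha\in(0,1)$ and $C>0$, depending only on $\Om,H,B,f$, such that
$$
\|u\|_{C^{1,\alpha}(\overline\Om)}\leq C
$$
for every nonnegative solution $u\in C^1(\overline\Om)$ of \eqref{eq} which vanishes on $\partial\Om$.
\end{theorem}
\begin{proof}
We use the boundary estimate of \cite{Li1}. Under (i) and \eqref{crs}, bounds for $u$ and $\Div A(\n u)$ give a $C^{1,\alpha}$ bound up to any smooth part of the boundary on which $u=0$, uniformly in $k\in[0,1]$. It therefore suffices to bound $\max u$.

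Suppose that $M_j=\max u_j=u_j(x_j)\to\infty$, and define $\ell_j$ by $B(M_j/\ell_j)=F(M_j)$. Then $M_j/\ell_j\to\infty$. Since $F(M_j)/B(M_j)\to\infty$, we also have $\ell_j\to0$. Let
$$
U_j=u_j(x_j+\ell_j\,\cdot)/M_j,
$$
so that $0\leq U_j\leq1=U_j(0)$. Let $(B_j,F_j)$ be the corresponding pair \eqref{scale}.

The functions $B_j$ satisfy \eqref{crs} with $k\ell_j/M_j$ in place of $k$ and with a constant $\Gamma$ independent of $j$. The function $f_j(t)=M_jf(M_jt)/F(M_j)$ tends to $0$ uniformly on $[0,T/M_j]$, and takes values in $[0,r]$ on $[T/M_j,1]$. Conditions (iii) and (iv) hold for $(B_j,F_j)$ outside an interval shrinking to $\{0\}$. Hence the argument of Remark \ref{compact} applies, and along a subsequence the pairs converge to a pair satisfying (ii)--(iv).

The $U_j$ are locally bounded in $C^{1,\alpha}$ up to the boundary. In particular $\dist(x_j,\partial\Om)/\ell_j\geq c>0$. If this ratio is unbounded, a subsequence converges to a bounded positive solution in $\R^n$, which contradicts Proposition \ref{entire}. Otherwise a subsequence converges to a bounded positive solution in a half space, which is $C^1$ up to the boundary and vanishes there. This contradicts Theorem \ref{half}.
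\end{proof}

\begin{remark}\rm
For the Finsler $p$-Laplacian with $1<p<n$ and $f(t)=t^s$, Theorem \ref{global} covers the whole range $p-1<s<p^*-1$, with no convexity assumption on $\Om$. The second order estimates of \cite{CRS} involve $\|u\|_{W^{1,\infty}}$, and under the assumptions of Theorem \ref{global} this norm is controlled by the data.
\end{remark}

\begin{remark}\rm
The monotonicity of $f$ is used in Step 4 of the proof of Proposition \ref{entire}, and we have not removed it. The argument also needs the strict inequality $r<p^*$, so it does not classify solutions in the critical case.
\end{remark}

\end{document}
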